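\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\iN}{\mathsf{N}}
\newcommand{\iL}{\mathsf{L}}
\newcommand{\iR}{\mathsf{R}}
\newcommand{\iS}{\mathsf{S}}
\newcommand{\iP}{\mathsf{P}}
\newcommand{\iE}{\mathsf{E}}
\newcommand{\ini}{^{\mathrm{in}}}
\newcommand{\fin}{^{\mathrm{fin}}}
\newcommand{\br}{\,|\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title[Non-differentiability of Mather's beta function]{Non-differentiability of Mather's beta function for smooth Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

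\begin{abstract}
Every closed manifold with first Betti number at least two carries a $C^\infty$ time-periodic Tonelli Lagrangian whose $\beta$-function is not differentiable at some completely irrational homology class. This disproves a conjecture of Mather, as well as a theorem stated by Massart for the two-torus. The construction also gives a $C^\infty$ metric on the three-torus whose stable norm is not differentiable at a completely irrational direction, and a $C^\infty$ Lagrangian whose quotient Aubry set is not totally disconnected.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the relation between the arithmetic of a homology class and the regularity of Mather's $\beta$-function at that class. We work in the framework of \cite{Mather91}. Let $M$ be a closed, connected manifold with first Betti number $b$, and let $\T=\R/\Z$. A function $L\co TM\times\T\to\R$ of class $C^2$ is called a Tonelli Lagrangian when
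\begin{enumerate}
\item it is superlinear in each fiber
\item its fiberwise Hessian is everywhere positive definite
\item its Euler-Lagrange flow is complete.
\end{enumerate}
Each compactly supported invariant probability measure $\mu$ has a homology class $[\mu]\in H_1(M,\R)$, given by $\langle[\omega],[\mu]\rangle=\int\omega\,d\mu$ for closed one-forms $\omega$. The $\beta$-function of $L$ is the convex function
\[
\begin{array}{rcl}
\beta\co H_1(M,\R)&\longrightarrow&\R\\
h&\longmapsto&\min\left\{\int L\,d\mu\co[\mu]=h\right\}.
\end{array}
\]
In one degree of freedom its corners are located by the following result.

\begin{theorem}[\cite{Mather90,Bangert94}]\label{circle}
When $M=\T$, every point of non-differentiability of $\beta$ is rational.
\end{theorem}

Let $\Gamma\subset H_1(M,\R)$ be the lattice of integer classes. Following Massart \cite{vmb2}, we call $h$ $k$-irrational if the closure of $\Z h$ in $H_1(M,\R)/\Gamma$ has dimension $k$, and completely irrational if $k=b$. The function $\beta$ is differentiable in $k$ directions at $h$ if its restriction to some $k$-dimensional affine subspace through $h$ is differentiable at $h$. The Differentiability Problem asks \textit{whether $k$-irrationality forces differentiability in $k$ directions}. Mather conjectured that it does when $L$ is $C^\infty$ (see \cite{vmb2,low}), and the main theorem of \cite{low} asserts that it does for every Tonelli Lagrangian on $\T^2$. We prove that both statements are false.

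\begin{theorem}\label{main}
Let
\begin{itemize}
\item $M$ be a closed, connected manifold with first Betti number $b$
\item $k$ be an integer with $1\leq k\leq b$, where $\dim M\geq 10$ if $k=1$.
\end{itemize}
Then there are a $C^\infty$ Tonelli Lagrangian on $M$ and a $k$-irrational class $h_0$ at which $\beta$ is differentiable in at most $k-1$ directions.
\end{theorem}

Thus Theorem \ref{circle} extends to no manifold with $b\geq2$. For $k=1$ we get a vertex of $\beta$ at an irrational class. On a surface all vertices are rational by \cite{vmb2}, so the problem is now settled for all closed surfaces: the answer is yes for $k\leq 1$, and no for $2\leq k\leq b$.

\begin{remark}
The case $M=\T^2$, $k=2$ contradicts \cite[Theorem 1.2]{low}. The gap is in Section 3 of that paper, where the Aubry set is treated as a subset of $\T^2$. The closed one-forms built there avoid its time-zero slice, whereas the argument needs closed one-forms on $\T^2\times\T$ which avoid the whole Aubry set. This objection, and our example, do not concern autonomous Lagrangians on $\T^2$.
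\end{remark}

The same construction answers two questions about geodesic flows.

\begin{theorem}\label{stable}
For every $n\geq3$ there is a $C^\infty$ Riemannian metric on $\T^n$ whose stable norm is not differentiable at some point with rationally independent coordinates.
\end{theorem}

\begin{theorem}\label{quotient}
There are a $C^\infty$ Riemannian metric $G$ and a smooth closed one-form $\omega$ on $\T^{21}$ such that the quotient Aubry set of the autonomous Lagrangian $\frac12G(v,v)-\omega(v)$ is not totally disconnected.
\end{theorem}

\subsection{Earlier work, and remaining questions}
The closest earlier result is due to Burago, Ivanov and Kleiner \cite{BIK}. For each finite $r$ they construct a $C^r$ metric with the property of Theorem \ref{stable}, on a torus whose dimension grows with $r$. The $C^\infty$ case is asked by Mather in \cite[Problem 2]{list}. By Bangert's theorem \cite{Bangert94} there is no such metric on $\T^2$, so the range $n\geq3$ is optimal.

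Theorem \ref{quotient} answers a problem from \cite{Mather04}, where Mather gives finitely differentiable examples whose quotient Aubry set is an interval. Total disconnectedness is known in low dimensions and for smooth mechanical Lagrangians \cite{Mather03,Sorrentino,FFR}.

Our examples come from a reversible machine which simulates itself, and several of the underlying ideas are borrowed. The realization of a tape machine as a piecewise affine map is due to Moore \cite{Moore}. Recursive machines without periodic orbits go back to Hooper \cite{Hooper}, and Cassaigne, Ollinger and Torres-Avil\'es \cite{COT} found a reversible one which is governed by a substitution. Self-simulation as a protection against noise is an idea of G\'acs \cite{Gacs}. Our Lagrangian is Ma\~n\'e's Lagrangian of a vector field \cite{Mane}, plus a potential.

We leave the following cases open.

\begin{problem}
Can the $\beta$-function of a $C^\infty$ Lagrangian have a vertex at an irrational class when $3\leq\dim M\leq9$?
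\end{problem}

\begin{problem}
Does Mather's conjecture hold for real-analytic Lagrangians?
\end{problem}

\section{Excess of curves and corners of $\beta$}

\subsection{Definition of the excess}
Suppose we are given a Riemannian metric $|\cdot|$ on $M$, a vector field $X_t$ on $M$ depending on $t\in\T$, and a function $V\geq0$ on $M\times\T$, all of class $C^\infty$. We define two metrics on $M\times\T$ by
\[
g_0:=dt^2+|dx-X_t(x)\,dt|^2,\qquad g:=(1+V)\,g_0 .
\]
The excess of a piecewise $C^1$ curve $\gamma$ in $M\times\T$ is
\[
e(\gamma):=\operatorname{length}_g(\gamma)-\int_\gamma dt .
\]
It is non-negative and additive, and it vanishes on the trajectories of $\partial_t+X$ contained in $\{V=0\}$. We write $f_t$ for the flow of $X$ from time $0$ to time $t$, and $f:=f_1$. For an $f$-invariant compact set $K$, we denote by $\hat K\subset M\times\T$ the union of the trajectories through $K\times\{0\}$. We identify $H_1(M\times\T,\R)$ with $H_1(M,\R)\times\R$.

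Our three theorems are consequences of the next one.

\begin{theorem}\label{key}
Let
\begin{itemize}
\item $M$ and $k$ be as in Theorem \ref{main}
\item $z_1,\dots,z_k\in\Gamma$ be linearly independent classes of orientation-preserving loops.
\end{itemize}
Then there exist $|\cdot|$, $X$, $V$ as above, a compact minimal set $K$ of $f$ with $\hat K=\{V=0\}$, and a subspace $W\subset H^1(M\times\T,\R)$ of dimension $b-k+1$, such that
\begin{enumerate}
\item[(i)] all trajectories in $\hat K$ have the same asymptotic cycle $(h_0,1)$, where $h_0=\sum_{a=1}^k\nu_az_a$ and $1,\nu_1,\dots,\nu_k$ are independent over $\Q$
\item[(ii)] for each smooth closed one-form $\eta$ with $[\eta]\in W$ there is $C>0$ such that every piecewise $C^1$ curve $\gamma$ satisfies
\[
\Big|\int_\gamma\eta\Big|\leq C\,(1+e(\gamma)).
\]
\end{enumerate}
\end{theorem}

Such classes $z_a$ always exist, since the square of any loop preserves orientation. Applying (ii) to long trajectories in $\hat K$, we see that $W$ annihilates $(h_0,1)$. Applying it to the iterates of a closed curve, we get
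\begin{equation}\label{closed}
\Big|\int_\gamma\eta\Big|\leq C\,e(\gamma)\qquad\mbox{for every closed curve }\gamma.
\end{equation}

\subsection{Proof of Theorem \ref{main} assuming Theorem \ref{key}}
Set
\[
L(x,v,t):=\tfrac12|v-X_t(x)|^2+\tfrac12V(x,t).
\]
Its Hamiltonian $H=\frac12|p|^2+p(X_t)-\frac12V$ satisfies $|\partial_tH|\leq \mathrm{const}\cdot(1+|H|)$. So the flow is complete and $L$ is a $C^\infty$ Tonelli Lagrangian. We have $L\geq0$, with equality along the trajectories in $\hat K$, which are therefore extremals. They carry an invariant measure, whose homology class is $h_0$. Hence $\beta(h_0)=0$. The class $h_0$ is $k$-irrational by Kronecker's theorem.

For a curve of the form $t\mapsto(x(t),t)$, the inequality of arithmetic and geometric means gives $e(\gamma)\leq\int L\,dt$. Take $w=[\eta]\in W$ and an invariant measure $\mu$. Apply (ii) to the extremals of duration $T$, integrate with respect to $\mu$, divide by $T$ and let $T\to\infty$. This gives $|\langle w,([\mu],1)\rangle|\leq C\int L\,d\mu$. Let $c$ be the component of $w$ in $H^1(M,\R)$. Since $w$ annihilates $(h_0,1)$, we have shown that
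\[
\forall h\in H_1(M,\R),\quad\beta(h)\geq C^{-1}|\langle c,h-h_0\rangle| .
\]
So $c$ vanishes on every subspace along which $\beta$ is differentiable at $h_0$. The map $w\mapsto c$ is injective on $W$, again because $W$ annihilates $(h_0,1)$. Such a subspace therefore has dimension at most $b-\dim W=k-1$. \qed

\subsection{Proof of Theorem \ref{stable} assuming Theorem \ref{key}}
Take $M=\T^{n-1}$ and $k=n-1$, and let $(z_a)$ be the canonical basis. Let $\|\cdot\|$ be the stable norm of $g$, and let $w\in W\setminus\{0\}$. By (\ref{closed}),
\[
\|z\|\geq\langle[dt],z\rangle+C^{-1}|\langle w,z\rangle|
\]
for all integer classes $z$, hence for all real classes. Closing up long trajectories in $\hat K$ gives $\|(h_0,1)\|\leq1$. So $[dt]\pm w/C$ are two distinct subgradients of the norm at the point $(\nu_1,\dots,\nu_k,1)$. \qed

\subsection{Proof of Theorem \ref{quotient} assuming Theorem \ref{key}}
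We use the following standard facts about autonomous Lagrangians (see \cite{FFR}). If the critical value is zero, the Peierls barrier $h(p,p')$ is the lower limit, as $T\to\infty$, of the least action of a curve from $p$ to $p'$ in time $T$. It is continuous. The projected Aubry set $\{p\co h(p,p)=0\}$ contains the projected supports of the minimizing measures. The quotient Aubry set is the metric space obtained from it by means of the semi-distance $h(p,p')+h(p',p)$. Each orbit of the Aubry set is mapped to one point of the quotient.

Take $M=\T^{10}$, $k=1$, $z_1$ the first basis vector, and $\theta:=\nu_1\notin\Q$. For dimensional reasons $W$ is the whole annihilator of $(h_0,1)$, so it contains the class of $\eta:=dx_1-\theta\,dt$. By (ii) the integrals of $\eta$ along arcs of trajectories in $\hat K$ are bounded. On a minimal set, a continuous function with bounded Birkhoff sums is a continuous coboundary \cite{GH}. So there is a continuous $\varphi\co K\to\R$ such that the integral of $\eta$ along the trajectory from $(x,0)$ to $(f(x),0)$ is $\varphi(f(x))-\varphi(x)$. The map
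\[
\Phi\co K\longrightarrow\T,\qquad\Phi(x):=x_1-\varphi(x),
\]
then satisfies $\Phi\circ f=\Phi+\theta$.

Let $\gamma$ be a curve from $(x,0)$ to $(y,0)$, with $x,y\in K$. By minimality we may close it with an arc of the trajectory of $y$ and an arbitrarily short segment. So (\ref{closed}) yields $|\int_\gamma\eta-\varphi(y)+\varphi(x)|\leq Ce(\gamma)$, whence
\begin{equation}\label{phase}
\operatorname{dist}_\T\Big(\Phi(y)-\Phi(x),\ \theta\int_\gamma dt\Big)\leq C\,e(\gamma).
\end{equation}

On $\T^{21}=M\times M\times\T$ put $\omega:=dt$ and
\[
G:=\big(1+V(x,t)+V(x',t)\big)\big(dt^2+|dx-X_t(x)dt|^2+|dx'-X_t(x')dt|^2\big).
\]
Adding a constant, we consider the Lagrangian $\frac12G(v,v)-dt(v)+\frac12$, which is at least $\sqrt{G(v,v)}-dt(v)$. The action of a curve is thus at least the excess of each of its two projections to $M\times\T$. The action vanishes along the suspension of $f\times f$ over $K\times K$, so the critical value is zero and $h\geq0$. An invariant measure $\mu$ on $K$ has full support, and $\mu\otimes\mu$ suspends to a minimizing measure. Hence $K\times K\times\{0\}$ lies in the projected Aubry set. Let $\varpi$ be the resulting map from $K\times K$ to the quotient. It is continuous and $f\times f$-invariant.

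Two points with the same image under $\varpi$ are joined by curves of arbitrarily small action. The two projections of such a curve have the same $\int dt$. By (\ref{phase}), the function $\Theta(x,x'):=\Phi(x)-\Phi(x')$ takes the same value at the two points. So $\Theta$ descends to a continuous function on the compact set $\varpi(K\times K)$.

Assume this set is totally disconnected, and fix $x\in K$. Then $(x,x)$ has an open and closed, $f\times f$-invariant neighborhood $U\subset K\times K$ on which $\Theta$ stays within $1/4$ of $0$. There are only finitely many distinct slices $U_y:=\{y'\co(y,y')\in U\}$, and $U_{f(y)}=f(U_y)$. Hence for some $m\geq1$ we have $U_{f^{mj}(x)}=U_x$ for all $j$. So $(f^{mj}(x),x)\in U$ for all $j$. But the values $\Theta(f^{mj}(x),x)=mj\theta$ are dense in $\T$, a contradiction. \qed

\section{Proof of Theorem \ref{key}}

Here is the plan. The map $f$ runs a machine which spells out a substitution sequence, and the letter $a$ makes the orbit travel along the class $z_a$. Level $m$ of the substitution is recorded in one cell of the tape. A curve which corrupts this cell changes $\int\eta$ by $O(|\tau|^m)$, where $\tau$ is a small eigenvalue of the substitution. The machine keeps the cell close to the head and reads it often, so that corrupting it costs an excess of order at least $\kappa^m$, with $\kappa>|\tau|$.

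\subsection{The substitution}\label{subst}
Put $d:=1$ if $k\geq2$, and $d:=5$ if $k=1$. Then
\[
2d\leq\dim M\qquad\mbox{and}\qquad\chi:=\tfrac34+\tfrac1d<k .
\]
Let $I:=[0,1]^d$. Fix $0<r<1/2$, depending only on $k$ and $d$, with the following property: for every integer $\ell\geq1$, the interior of $I$ contains $54(k+1)$ closed cubes of side $r$ and $6(k+1)\ell$ closed cubes of side $r\ell^{-1/d}$, all parallel to the axes and pairwise disjoint.

Choose an integer $N\geq3$ with $(N-1)^k>(N+1)^\chi$. We call $0,1,\dots,k$ the \emph{letters}. Let $A$ be the matrix indexed by the letters with $A_{a,a+1}=1$ (indices modulo $k+1$), $A_{a,a}=N$ for $a\neq0$, and all other entries zero. It is primitive, and its characteristic polynomial is $x(x-N)^k-1$. By Rouch\'e's theorem one root $\tau_0$ has modulus less than one, and all others have modulus greater than one. So $\tau_0$ is real and $|\tau_0|\leq(N-1)^{-k}$. The polynomial is irreducible over $\Q$, since a non-constant monic integer factor not vanishing at $\tau_0$ would have a constant term of modulus greater than one.

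Let $\nu=(\nu_0,\dots,\nu_k)$ be the left Perron eigenvector of $A$ with sum one. The rational vectors orthogonal to $\nu$ form a proper $A$-invariant subspace of $\Q^{k+1}$, which is zero by irreducibility. Hence $1,\nu_1,\dots,\nu_k$ are independent over $\Q$. Let $\rho\neq0$ be a real vector with $A\rho=\tau_0\rho$.

Now choose $n_0$ so large that all entries of $A^{n_0}$ are at least $8$, and that, with $\ell:=(N+1)^{n_0}$ and $\tau:=\tau_0^{n_0}$,
\begin{equation}\label{kappa}
|\tau|<\kappa:=r^3\ell^{-\chi}.
\end{equation}
Note that $\kappa<1/8$. For each letter $a$ choose a word $\sigma(a)$ which contains each letter $a'$ exactly $(A^{n_0})_{a,a'}$ times, and which ends with $0$. Its length lies between $8$ and $\ell$. The sum of $\rho$ over the letters of $\sigma^m(a)$ is $\tau^m\rho(a)$.

\subsection{The machine}
There are six \emph{instructions} $\iN,\iL,\iR,\iS,\iP,\iE$. Each has a \emph{program}, which is a word of at most seven instructions. The program of $\iN$ is empty, and the others are
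\[
\iL\mapsto\iS\iR\iR\iL,\quad
\iR\mapsto\iL\iL\iR\iS,\quad
\iS\mapsto\iS\iL\iS\iR\iS,\quad
\iP\mapsto\iS\iL\iS\iP\iS\iR\iS,\quad
\iE\mapsto\iP .
\]
A \emph{label} is a pair $\lambda=(a,\mathsf I)$ made of a letter and an instruction. Let $\Sigma(\lambda)$ be the word of labels whose letters spell $\sigma(a)$, and whose instructions spell the program of $\mathsf I$, then as many $\iN$ as needed, then one $\iE$. Its last label is always $(0,\iE)$.

A \emph{symbol} is a pair $s=(\lambda,i)$ with $1\leq i\leq|\Sigma(\lambda)|$. We use the following notation.
\begin{itemize}
\item $[s]$ is the $i$-th label of $\Sigma(\lambda)$. The letter and the instruction of $s$ are those of $[s]$.
\item $\lambda\ini:=(\lambda,1)$ and $\lambda\fin:=(\lambda,|\Sigma(\lambda)|)$ are the \emph{initial} and \emph{final} symbols. A symbol is final exactly when its instruction is $\iE$.
\item $s^+:=(\lambda,i+1)$ if $s$ is not final.
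\item $s$ is \emph{special} if $i\leq8$ or $s$ is final.
\end{itemize}
There are at most $6(k+1)\ell$ symbols, and at most $54(k+1)$ special ones. Define a partial map $\pi$ on pairs of symbols by
\[
\begin{array}{rcll}
\pi\big([s]\fin,s\big)&:=&\big([s^+]\ini,s^+\big)&\mbox{if $s$ is not final,}\\[2pt]
\pi\big((0,\iE)\fin,s\big)&:=&\big([s]\ini,s\big)&\mbox{if $s$ is initial.}
\end{array}
\]
The two clauses have disjoint domains and disjoint images, and $\pi$ is injective.

A \emph{configuration} $(q;\ \cdots u_2u_1\br v_1v_2\cdots)$ consists of a symbol $q$, called the state, and a bi-infinite row of symbols divided by a bar. The machine is the partial map $F$ which executes the instruction of $q$:
\begin{itemize}
\item $\iN$ leaves the row unchanged
\item $\iL$ moves the bar to the left past $u_1$, and $\iR$ moves it to the right past $v_1$
\item $\iS$ exchanges $u_1$ and $v_1$
\item $\iP$ replaces $(u_1,v_1)$ with $\pi(u_1,v_1)$
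\item $\iE$ replaces $(q,u_1)$ with $\pi(q,u_1)$.
\end{itemize}
In the first five cases the new state is $q^+$. When the required value of $\pi$ is undefined, so is $F$. The new state tells which instruction was executed, and it determines $q$ unless this instruction is $\iE$. As $\pi$ is injective, $F$ is injective. It is a homeomorphism between two open and closed sets of configurations.

The machine simulates itself through the map
\[
\iota(s;\ \cdots u_2u_1\br v_1v_2\cdots):=([s]\ini;\ \cdots v_2v_1\,s\br u_1u_2\cdots),
\]
which reflects the row and inserts the old state to the left of the bar.

\begin{lemma}\label{simulation}
If $F$ is defined at a configuration $\zeta$ with state $s$, then $F^{|\Sigma([s])|}(\iota\zeta)=\iota(F\zeta)$, and the labels of the states executed on the way spell $\Sigma([s])$.
\end{lemma}

\begin{proof}
Write $u,w,v$ for $u_1,u_2,v_1$. According to the instruction of $s$, its program acts on the row of $\iota\zeta$ as follows:
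\begin{equation}\label{table}
\begin{aligned}
\iL:\quad&vs\br uw\xrightarrow{\iS}vu\br sw\xrightarrow{\iR}vus\br w\xrightarrow{\iR}vusw\br{}\xrightarrow{\iL}vus\br w\\
\iR:\quad&vs\br u\xrightarrow{\iL}v\br su\xrightarrow{\iL}{}\br vsu\xrightarrow{\iR}v\br su\xrightarrow{\iS}s\br vu\\
\iS:\quad&vs\br u\xrightarrow{\iS}vu\br s\xrightarrow{\iL}v\br us\xrightarrow{\iS}u\br vs\xrightarrow{\iR}uv\br s\xrightarrow{\iS}us\br v\\
\iP:\quad&vs\br u\xrightarrow{\iS\iL\iS}u\br vs\xrightarrow{\iP}u'\br v's\xrightarrow{\iS}v'\br u's\xrightarrow{\iR\iS}v's\br u'\\
\iE:\quad&s\br u\xrightarrow{\iP}s'\br u' .
\end{aligned}
\end{equation}
Here $(u',v')=\pi(u,v)$ in the fourth line, and $(s',u')=\pi(s,u)$ in the fifth. Nothing else happens to the row until the state is $[s]\fin$. If $s$ is not final, the first clause of $\pi$ then turns $s$ into $s^+$ and the state into $[s^+]\ini$. If $s$ is final, then $[s]=(0,\iE)$ and $s'$ is initial, so the second clause turns the state into $[s']\ini$. In each case we reach $\iota(F\zeta)$.
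\end{proof}

The programs of $\iL$ and $\iR$ each contain two moves which cancel. Their role will appear in Lemma \ref{refresh}.

Take $\zeta$ in the domain of $F$, with letter $a$. By the lemma, $\iota^m\zeta$ has an orbit segment whose letters spell $\sigma^m(a)$. Any limit point of the midpoints of these segments has a bi-infinite orbit, all of whose finite words of letters occur in the words $\sigma^m(a)$. The configurations with this property form a compact invariant set. We fix a minimal subset $K_0$ of it. Since $\sigma$ is primitive, each letter $a$ has frequency $\nu_a$ along every orbit in $K_0$ (see \cite[Chapter 5]{Queffelec}).

\subsection{The vector field and the potential}\label{realization}
Let $n:=\dim M$. Choose the metric of $M$ so that $M$ contains a large Euclidean ball $D$. In the interior of $D$ place disjoint closed unit cubes $Q_q$, one for each symbol $q$. We identify each of them by a translation with $I\times I\times[0,1]^{n-2d}$.

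In the interior of $I$ choose disjoint closed cubes $I_s$, one for each symbol $s$, of side $r$ if $s$ is special and $r\ell^{-1/d}$ otherwise. Let $\Delta>0$ be the least distance between two of them. Let $\phi_s$ be the homothety of $\R^d$ with positive ratio which maps $I$ onto $I_s$. For the empty word, let $\phi_\emptyset$ be the identity.

The map $F$ consists of finitely many \emph{rules}. A rule replaces a state $q$ and words $u,v$, lying immediately to the left and to the right of the bar, with $q',u',v'$. These four words have length at most one, and consist of the symbols which the instruction involves. To the rule we associate the affine map
\[
\begin{array}{rcl}
\phi_u(I)\times\phi_v(I)\times[0,1]^{n-2d}\subset Q_q&\longrightarrow&Q_{q'}\\
(x,y,z)&\longmapsto&\big(\phi_{u'}\phi_u^{-1}(x),\ \phi_{v'}\phi_v^{-1}(y),\ z\big).
\end{array}
\]
The domains of these maps are disjoint boxes, whose union we call $B$. The images are disjoint too, because $F$ is injective. Put $z_0:=0$.

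\begin{lemma}\label{isotopy}
There is a $C^\infty$ time-periodic vector field $X$ on $M$ such that
\begin{itemize}
\item its time-one map $f$ agrees with the above maps on $B$
\item if $p\in B\cap Q_q$ and $q$ has letter $a$, the path $(f_t(p))_{0\leq t\leq1}$, closed by a segment in $D$, has homology class $z_a$.
\end{itemize}
\end{lemma}

\begin{proof}
Join the center of each box to the center of its image by a smooth path, parametrized by $[\frac13,\frac23]$, which closes up in $D$ to an orientation-preserving loop of the prescribed class. The graphs of these paths are curves in $M\times[\frac13,\frac23]$, which has dimension at least three. After a small perturbation they are disjoint. Along each path choose a field of frames which is standard at both ends.

During $[0,\frac13]$, shrink each box affinely to a tiny cube about its center. During $[\frac13,\frac23]$, carry this cube along the path by means of the frames and the exponential map. During $[\frac23,1]$, expand it affinely to the image box. The maps of the rules have positive diagonal linear parts, so this is an isotopy of embeddings of $B$ which ends with those maps. We reparametrize it to be smooth, and stationary near $t=0,1$. Extending its velocity field to $M$ gives $X$.
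\end{proof}

We code the configuration $(q;\ \cdots u_2u_1\br v_1v_2\cdots)$ by the point $(x,y,\frac12,\dots,\frac12)$ of $Q_q$, where
\[
\{x\}=\bigcap_i\phi_{u_1}\cdots\phi_{u_i}(I),\qquad\{y\}=\bigcap_i\phi_{v_1}\cdots\phi_{v_i}(I).
\]
This coding is continuous and injective, and carries $F$ to $f$. The image $K$ of $K_0$ is a minimal set of $f$ contained in the interior of $B$. Let $V\geq0$ be any $C^\infty$ function whose zero set is $\hat K$. Assertion (i) of Theorem \ref{key} follows from Lemma \ref{isotopy} and the frequencies of the letters.

Let $W$ be the space of classes $w\in H^1(M\times\T,\R)$ such that the vector $\big(\langle w,(z_a,1)\rangle\big)_{0\leq a\leq k}$ is a multiple of $\rho$. The $k+1$ classes $(z_a,1)$ are independent, so $\dim W=b-k+1$. It remains to prove (ii).

\subsection{Reduction to pseudo-orbits}
A \emph{pseudo-orbit} is a finite sequence of points $p_t\in B$, indexed by consecutive integers, such that $p_{t+1}$ lies in the same cube $Q_q$ as $f(p_t)$. Let $q_t$ be the symbol with $p_t\in Q_{q_t}$, and $a_t$ its letter. Put
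\[
\epsilon_t:=|p_{t+1}-f(p_t)|,\qquad\mathcal E:=\sum_t\epsilon_t^2 .
\]

\begin{proposition}\label{pseudo}
There is $C$ such that every pseudo-orbit satisfies
\[
\Big|\sum_t\rho(a_t)\Big|\leq C(1+\mathcal E).
\]
\end{proposition}

Let us deduce (ii) from this. Lift $\gamma$ to $M\times\R$. Cut it when it first reaches each integer level $j$ which is at least the initial value of $t$ and at most the final one. The first and last pieces (or all of $\gamma$, if there is no such $j$) have $\int dt\leq1$, hence length at most $1+e(\gamma)$. So we may ignore them. The other pieces are arcs $\gamma_j$ from $(p_j,j)$ to $(p_{j+1},j+1)$, of length $1+e_j$, where $e_j:=e(\gamma_j)$. Call $\gamma_j$ \emph{cheap} if $e_j\leq e_*$, where $e_*\in(0,1]$ is a small constant.

The set $(M\setminus B)\times\{0\}$ is at positive distance from $\hat K$. So if $p_j\notin B$, then $V$ is bounded away from zero on an initial part of $\gamma_j$ of definite $g_0$-length. Since $e_j\geq\operatorname{length}_g(\gamma_j)-\operatorname{length}_{g_0}(\gamma_j)$, we can choose $e_*$ so that every cheap arc starts in $B$.

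Along a cheap arc, Minkowski's inequality gives
\[
1+\Big(\int|\dot x-\dot t\,X_t(x)|\Big)^2\leq(1+e_j)^2\leq1+3e_j .
\]
Moreover $|t-j|\leq2$ along the arc. Hence the curve $f_{t-j}^{-1}(x)$, whose velocity is $Df_{t-j}^{-1}(\dot x-\dot tX_t(x))$, has length $O(\sqrt{e_j})$. So $\gamma_j$ is homotopic, with fixed ends, to the trajectory from $(p_j,j)$ to $(f(p_j),j+1)$ followed by a path of length $O(\sqrt{e_j})$ in $M\times\{j+1\}$. If $e_*$ is small, this path stays in $D$ and cannot join two different cubes $Q_q$.

Consider a maximal string of consecutive cheap arcs. Their initial points form a pseudo-orbit with $\mathcal E=O(\sum e_j)$. By Lemma \ref{isotopy}, and because $\eta$ is exact on $D\times\{0\}$, the integral of $\eta$ along the string differs by a bounded amount from $\sum\langle[\eta],(z_{a_j},1)\rangle$. This sum is a fixed multiple of $\sum\rho(a_j)$, so it is $O(1+\sum e_j)$ by Proposition \ref{pseudo}. At most $e(\gamma)/e_*$ arcs are not cheap. Their total length is therefore $O(e(\gamma))$, and there are at most $1+e(\gamma)/e_*$ strings. Adding up, we obtain (ii).

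The rest of the paper proves Proposition \ref{pseudo}. We fix a pseudo-orbit. From now on times are integers.

\subsection{Cards and steps}
Each $p_t$ lies in the box of one rule. To keep track of these rules, take a bi-infinite row of distinguishable \emph{cards}, divided by a bar, and at time $t$ apply to it the instruction of $q_t$. Thus $\iL$ and $\iR$ move the bar, $\iS$ exchanges the two cards next to the bar, and $\iN,\iP,\iE$ move nothing. The row \emph{at time $t$} is the row just before this operation.

We say that $\iL$ and $\iE$ \emph{handle} the card to the left of the bar, $\iR$ handles the card to the right, $\iS$ and $\iP$ handle both, and $\iN$ handles none. A card is next to the bar just before and just after it is handled, and it can change sides only when it is handled.

The rule at time $t$ specifies a symbol \emph{read} and a symbol \emph{written} on each handled card. The two are equal unless the rule applies $\pi$. A card \emph{carries} the last symbol written on it. Before it is first handled, it carries the first symbol to be read on it, or any symbol if there is none. An \emph{error} on a card occurs when the symbol read is not the symbol carried. We also introduce an extra card $c_0$, outside the row, which carries the state. No error occurs on $c_0$.

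An \emph{$m$-structure} on an interval of times $J$ is a word $\Lambda$ of labels such that $([q_t])_{t\in J}=\Sigma^m(\Lambda)$. For $0\leq j\leq m$, the labels of $\Sigma^{m-j}(\Lambda)$ then divide $J$ into intervals, which we call \emph{$j$-steps}. Each $j$-step has a label, hence a letter $a$ and an instruction. Its length lies between $8^j$ and $\ell^j$, and the sum of $\rho(a_t)$ over it is $\tau^j\rho(a)$.

We define the \emph{$j$-row} at the beginning and at the end of each $j$-step. The $0$-row is the row of cards. The $(j+1)$-row is obtained from the $j$-row by removing the card to the left of the bar, and reflecting. Now read (\ref{table}) as a description of the motion of cards, which does not depend on the symbols they carry. By induction on $j$, the removed card is always the same one, which we call $c_{j+1}$, and across each $(j+1)$-step the $(j+1)$-row moves according to the instruction of that step.

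The \emph{zone} of a $j$-step is the set of cards of the $j$-row which its instruction would handle, except that the zone is empty for the instruction $\iE$. We record two more consequences of (\ref{table}).

\begin{enumerate}
\item[(A)] Consider a $(j+1)$-step with zone $Z$. In the $j$-row at its beginning, the cards of $Z\cup\{c_{j+1}\}$ are consecutive. Let $y$ be the next card on their right, and let $Y:=Z\cup\{c_{j+1},y\}$, a block of at most four cards. During the step, the $j$-row changes only within $Y$, the bar stays inside $Y$ or at one of its ends, and the zones of the $j$-steps lie in $Y$. If the instruction is $\iN$, the $j$-row does not move and these zones are empty.

\item[(B)] For $j\geq1$, a $j$-step with instruction $\iP$ or $\iE$ contains exactly one $(j-1)$-step with instruction $\iP$, and the other $j$-steps contain none. Following these $\iP$'s down to level $0$, we attach to each $j$-step with instruction $\iE$ one application of $\pi$, which we say \emph{belongs} to it (for $j=0$ it is the step itself). Its arguments are read on $c_j$ and on the card to the left of the bar in the $j$-row, in this order. The latter card is $c_{j+1}$ if $j<m$. If $j\geq1$, this application takes place in the first $(j-1)$-step. All other applications of $\pi$ during $J$ come from $m$-steps with instruction $\iP$, and involve none of $c_0,\dots,c_m$.
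\end{enumerate}

\subsection{Two estimates on the motion of a card}
In this subsection $J$ has an $(m+1)$-structure, and $c:=c_{m+1}$. Given $t\in J$, let $J_j$ be the $j$-step which contains $t$. The cards $c_j$, $1\leq j\leq m$, for which the instruction of $J_j$ is not $\iN$ are called \emph{active} at time $t$.

\begin{lemma}\label{depth}
Let $t\in J$ and $0\leq j\leq m$. In the $j$-row at the beginning of $J_j$, the card $c$ is separated from the bar by at most $m-j$ active cards and at most $(m-j)/2+4$ other cards.
\end{lemma}

\begin{proof}
The active cards of the $j$-row are among $c_{j+1},\dots,c_m$, which gives the first bound. Let $Z_j$ be the zone of $J_j$. Let $U_j$ consist of $Z_j\setminus\{c\}$ and the cards between $c$ and the bar in the $j$-row at the beginning of $J_j$. Let $n_j$ be the number of cards of $U_j$ which are not active. By (A) applied to $J_{m+1}$, we have $n_m\leq3$.

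For $j<m$ apply (A) to $J_{j+1}$, and consider the position of $c$ in the $j$-row at the beginning of $J_{j+1}$. There are three cases.
\begin{enumerate}
\item $c\in Z_{j+1}$. Then $U_j\subset Y\setminus\{c\}$, so $n_j\leq3$.
\item $c\notin Z_{j+1}$, and $c$ is to the right of the bar. Then $y=c$ or $y\in U_{j+1}$, so $U_j\subset U_{j+1}\cup\{c_{j+1}\}$. If $c_{j+1}$ is not active, then $U_j=U_{j+1}$. Hence $n_j\leq n_{j+1}$.
\item $c\notin Z_{j+1}$, and $c$ is to the left of the bar. Then $U_j\subset U_{j+1}\cup\{c_{j+1},y\}$. If $c_{j+1}$ is not active, then $y\notin U_j$. Hence $n_j\leq n_{j+1}+1$.
\end{enumerate}
In the third case $c$ lies to the left of the block $Y$. So $c\notin Z_j$, and $c$ is still to the left of the bar in the $j$-row at the beginning of $J_j$. Because of the reflection, the index $j-1$ then falls under the second case. Thus the third case never occurs twice in succession, and $n_j\leq3+\lceil(m-j)/2\rceil$.
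\end{proof}

\begin{lemma}\label{refresh}
Two consecutive times of $J$ at which $c$ is handled differ by at most $2\ell^{3m/4+7}$.
\end{lemma}

\begin{proof}
Consider a $j$-step, and let $\cdots u_2u_1\br v_1v_2\cdots$ be the $j$-row at its beginning. We claim that the following cards are handled, in the $0$-row, at some time during the step:
\begin{itemize}
\item $v_i$ for $i\leq\lfloor j/2\rfloor+1$, if the instruction is $\iR$
\item $u_i$ for $i\leq\lceil j/2\rceil+1$, if the instruction is $\iL$.
\end{itemize}
This is clear for $j=0$, and we proceed by induction. In the program of $\iR$, the second $\iL$ starts from the $(j-1)$-row $\cdots v_2v_1\br c_j\cdots$. So $v_i$ is handled for $i\leq\lceil(j-1)/2\rceil+1=\lfloor j/2\rfloor+1$. In the program of $\iL$, the second $\iR$ starts from $\cdots u_1c_j\br u_2u_3\cdots$. So $u_i$ is handled for $2\leq i\leq\lfloor(j-1)/2\rfloor+2=\lceil j/2\rceil+1$, and $u_1$ is handled because it has changed sides. This proves the claim.

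Now put $j:=\lceil3m/4\rceil+3$, so that $j+3\leq3m/4+7$. By (B), $c$ is handled in every $(m+1)$-step. This is enough if $m+1\leq j+3$.

Otherwise it suffices to show that $c$ is handled in every $(j+3)$-step. Such a step contains a $(j+2)$-step with instruction $\iE$, hence a $(j+1)$-step with instruction $\iP$, hence a $j$-step with instruction $\iL$ and another with instruction $\iR$. By Lemma \ref{depth}, at the beginning of each of these two steps the rank of $c$ in the $j$-row, counted from the bar, is at most
\[
\tfrac32(m-j)+5\leq\tfrac j2 .
\]
If $c$ is on the left at the beginning of the $\iL$ step, or on the right at the beginning of the $\iR$ step, the claim applies. If neither holds, $c$ has changed sides between the two, so it has been handled.
\end{proof}

\subsection{The cost of an error}
We call an $m$-structure on $J$ \emph{good} if
\begin{enumerate}
\item[(G1)] no error occurs on $c_1,\dots,c_m$ during $J$
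\item[(G2)] for $j<m$, at the beginning of the $i$-th $j$-step of a $(j+1)$-step with label $\lambda$, the card $c_j$ carries $(\lambda,i)$
\item[(G3)] at the beginning of an $m$-step with label $\lambda$, the card $c_m$ carries a symbol $s$ with $[s]=\lambda$.
\end{enumerate}
The $0$-structure of any interval is good.

\begin{lemma}\label{evolution}
In a good $m$-structure, consider a $j$-step, $0\leq j\leq m$, at the beginning of which $c_j$ carries $s$. The symbol on $c_j$ changes exactly once during the step.
\begin{itemize}
\item If $s$ is not final, it becomes $s^+$.
\item If $s$ is final, it is changed by the application of $\pi$ which belongs to the step. It becomes $[s']\ini$, where $s'$ is the symbol which this application writes on the other card.
\end{itemize}
In particular, if the instruction of the step is not $\iN$, then $c_j$ carries a special symbol throughout the step.
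\end{lemma}

\begin{proof}
For $j=0$ this is the definition of the rules. Let $j\geq1$. The label of the step is $[s]$, by (G2) or (G3). By (G1) and (B), only two applications of $\pi$ can affect $c_j$. One belongs to the step itself. It occurs only if $s$ is final, during the first $(j-1)$-step, and it has the stated effect. The other belongs to the last $(j-1)$-step. Its first argument is $[s]\fin$, by (G2) and induction on $j$. So it turns $s$ into $s^+$ if $s$ is not final, and leaves the symbol on $c_j$ unchanged otherwise.

The last assertion holds because programs have length at most seven.
\end{proof}

\begin{lemma}\label{cost}
There is $\delta>0$, independent of $m$ and of the pseudo-orbit, with the following property. Let
\begin{itemize}
\item $J$ have an $(m+1)$-structure whose underlying $m$-structure is good
\item $t_0<t_1$ be consecutive times of $J$ at which $c_{m+1}$ is handled, with an error on $c_{m+1}$ at time $t_1$.
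\end{itemize}
Then $\sum_{t_0\leq t<t_1}\epsilon_t^2\geq\delta\kappa^m$.
\end{lemma}

\begin{proof}
Suppose that $c:=c_{m+1}$ lies to the left of the bar at the times $t_0<t\leq t_1$, and let $x_t\in I$ be the first component of $p_t$. If $c$ lies to the right, use the second component instead.

Let $t_1'$ be the first time in $(t_0,t_1]$ at which an error occurs on $c$ or on a card lying between $c$ and the bar. Call that card $c'$, and let $t_0'$ be the previous time at which it was handled. Since $c$ is next to the bar at time $t_0+1$, we have $t_0'\geq t_0$. Let $s$ be the symbol written on $c'$ at time $t_0'$, and $s'\neq s$ the symbol read at time $t_1'$.

For $t_0'<t\leq t_1'$, let $s_1,\dots,s_i$ be the symbols carried at time $t$ by the cards between the bar and $c'$, starting from the bar. Put
\[
\Psi_t:=\phi_{s_1}\circ\dots\circ\phi_{s_i},\qquad\xi_t:=\Psi_t^{-1}(x_t)\in\R^d .
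\]
These cards lie between the bar and $c$, and by Lemma \ref{evolution} the active ones carry special symbols. By Lemma \ref{depth} with $j=0$, the ratio of $\Psi_t$ is therefore at least
\[
r_m:=r^m\big(r\ell^{-1/d}\big)^{m/2+4}.
\]
At a time $t_0'<t<t_1'$ the card $c'$ is not handled, and there is no error to the left of the bar. So the first component of $f(p_t)$ is $\Psi_{t+1}(\xi_t)$, whence $|\xi_{t+1}-\xi_t|\leq\epsilon_t/r_m$. At the times $t_0'+1$ and $t_1'$ the map $\Psi_t$ is the identity. Thus $\xi_{t_0'+1}$ is within $\epsilon_{t_0'}$ of $I_s$, and $\xi_{t_1'}\in I_{s'}$. It follows that
\[
\sum_{t_0\leq t<t_1}\epsilon_t\geq\Delta\,r_m .
\]
By the Cauchy-Schwarz inequality and Lemma \ref{refresh},
\[
\sum_{t_0\leq t<t_1}\epsilon_t^2\geq\frac{\Delta^2r_m^2}{2\ell^{3m/4+7}}
=\frac{\Delta^2r^8}{2\ell^{7+8/d}}\,\big(r^3\ell^{-3/4-1/d}\big)^m ,
\]
and the last factor is $\kappa^m$.
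\end{proof}

\subsection{Proof of Proposition \ref{pseudo}}
For an interval $J$, let $\mathcal E(J)$ be the sum of the $\epsilon_t^2$ with $t,t+1\in J$.

\begin{lemma}\label{refine}
Let $J$ have a good $m$-structure, and put $n_J:=1+\delta^{-1}\kappa^{-m}\mathcal E(J)$. Then we can remove at most $(3+2n_J)\ell$ of its $m$-steps so that what remains is a union of at most $1+n_J$ disjoint intervals, each with a good $(m+1)$-structure.
\end{lemma}

\begin{proof}
Consider the symbols carried by $c_m$ at the beginnings of the successive $m$-steps. By Lemma \ref{evolution} they run through complete lists $\lambda\ini,(\lambda,2),\dots,\lambda\fin$, apart from at most $\ell$ steps at each end of $J$. We remove these end steps. By (G3), the labels of the $m$-steps of a complete list spell $\Sigma(\lambda)$. So the remaining interval $J'$, if it is not empty, has an $(m+1)$-structure which satisfies (G2).

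Let $c:=c_{m+1}$. For all errors on $c$ during $J'$, except possibly the first, the previous handling of $c$ also lies in $J'$. The corresponding intervals $[t_0,t_1)$ are disjoint. By Lemma \ref{cost} there are at most $n_J$ errors on $c$ during $J'$.

Remove the first $(m+1)$-step of $J'$, each $(m+1)$-step which contains an error on $c$, and the $(m+1)$-step following each of the latter. We have now removed at most $(3+2n_J)\ell$ of the $m$-steps. At most $1+n_J$ intervals remain, and they satisfy (G1) and (G2).

To check (G3), take a remaining $(m+1)$-step, with label $\lambda$. The preceding $(m+1)$-step lies in $J'$ and contains no error on $c$. By Lemma \ref{evolution}, the application of $\pi$ which belongs to its last $m$-step writes some symbol $s'$ on $c$ and $[s']\ini$ on $c_m$, and $[s']=\lambda$. By (B), no later application of $\pi$ in that $(m+1)$-step involves $c$. So $c$ still carries $s'$ when our step begins.
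\end{proof}

Start from the whole time interval of the pseudo-orbit, with its $0$-structure, and apply Lemma \ref{refine} repeatedly. At stage $m$ we have $N_m$ disjoint intervals with good $m$-structures, where
\[
N_0=1,\qquad N_{m+1}\leq2N_m+\delta^{-1}\kappa^{-m}\mathcal E .
\]
Since $\kappa<1/8$, this gives $N_m\leq C_1\kappa^{-m}(1+\mathcal E)$. Hence at most $C_2\kappa^{-m}(1+\mathcal E)$ of the $m$-steps are removed at stage $m$. Here $C_1$ and $C_2$ depend neither on $m$ nor on the pseudo-orbit.

Every time is eventually removed, because an $m$-step has length at least $8^m$. A removed $m$-step contributes at most $|\tau|^m\max|\rho|$ to the sum. Therefore
\[
\Big|\sum_t\rho(a_t)\Big|\leq C_2\max|\rho|\,(1+\mathcal E)\sum_{m\geq0}\Big(\frac{|\tau|}{\kappa}\Big)^m ,
\]
and the series converges by (\ref{kappa}). This proves Proposition \ref{pseudo}, and with it Theorem \ref{key}. \qed

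\end{document}
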